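\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\o}{{\mathcal O}}
\newcommand{\z}{{\mathbb Z}}
\newcommand{\q}{{\mathbb Q}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\f}{{\mathbb F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\toto}{\rightrightarrows}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\red}{\operatorname{red}}
\newcommand{\dist}{\operatorname{Dist}}
\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\out}{\operatorname{Out}}
\newcommand{\pic}{\operatorname{Pic}}
\newcommand{\GL}{\operatorname{GL}}

\begin{document}

\title{Existence of quotients by finite correspondences}
\author{Claude}
\date{Autonomous unpublished manuscript}
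\maketitle

Let $p_1,p_2:Z\to X$ be finite morphisms. We would like to glue $p_1(z)$ to
$p_2(z)$, that is, to find a universal finite morphism $X\to Y$ that equalizes
$p_1$ and $p_2$. Quotients by finite groups, push-outs of finite morphisms and
the passage from a normalization back to a non-normal variety are all of this
form.

Two things can go wrong. First, repeated gluing may identify infinitely many
points. If $p_1,p_2$ define a linear group action, the theorems of Jordan and
Minkowski tell us how long to wait before concluding that this happens. A
multivalued correspondence, however, comes with no group and no vector space.
Second, even if the equivalence relation is finite, there may be too few
invariant functions. Koll\'ar \cite{kol} showed that this occurs in
characteristic 0, already on smooth varieties, but never in characteristic $p$.

This note deals with both difficulties. We extend the theorems of Jordan and
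Minkowski to correspondences on projective varieties of any dimension, and we
identify the only obstruction to forming the quotient by a finite equivalence
relation. Together, these give an algorithm that decides every finite gluing
problem for projective schemes over $\bar\q$.

\section{Gluing data and their quotients}

\begin{defn}[Gluing data]\label{datum.defn}
Let $k$ be a field of characteristic 0. A {\it space} is a separated algebraic
space of finite type over $k$. A {\it gluing datum} $Z\toto X$ is a pair of
finite morphisms of spaces $p_1,p_2:Z\to X$. Neither space need be reduced.

For an algebraically closed field $\Omega\supset k$, the relations
$p_1(z)\sim p_2(z)$ generate an equivalence relation on $X(\Omega)$. Its
equivalence classes are the {\it classes} of the datum. Following \cite{bel},
the datum is called {\it finitary} if there is an upper bound for the
cardinality of the classes. ``Every class has at most $c$ elements'' is a first
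order statement, so this does not depend on $\Omega$. Finite equivalence
relations, set theoretic or scheme theoretic, are finitary data.

A {\it geometric quotient} is a finite morphism $q:X\to X/Z$ that is universal
among morphisms to algebraic spaces with $qp_1=qp_2$, and whose geometric
fibers are the classes.
\end{defn}

\begin{defn}[Polarized data]\label{pol.defn}
A {\it polarized datum} is a gluing datum together with a line bundle $L$ on
$X$ such that
\begin{enumerate}
\item $X$ is a normal, projective, geometrically integral variety of dimension
$n\geq 1$ and $Z$ is normal of pure dimension $n$,
\item $L$ is ample and globally generated, and $p_1^*L\cong p_2^*L$.
\end{enumerate}
Its {\it size} is the maximum of $n$, $\deg p_1+\deg p_2$ and $(L^n)$.
\end{defn}

A finitary datum satisfying (\ref{pol.defn}.1) has a normal projective quotient
(\ref{known.say}.2), so it always admits such an $L$. The first theorem
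describes the quotient map.

\begin{thm}\label{jordan.thm}
There are computable functions $c(s)$ and $c(s,\delta)$ with the following
properties. Let $Z\toto X$ be a finitary polarized datum of size $\leq s$ and
set $Y:=X/Z$.
\begin{enumerate}
\item There is a factorization $X\to X_1\to Y$ such that, if $W$ is the Galois
closure of $X_1\to Y$ over $\bar k$, then $X\to X_1$ and $W\to X_{1,\bar k}$
have degree $\leq c(s)$ and the Galois group of $W\to Y_{\bar k}$ has an
abelian subgroup of index $\leq c(s)$.
\item If $k$ is a number field of degree $\leq\delta$, then every class has at
most $c(s,\delta)$ elements.
\end{enumerate}
\end{thm}

The bounds do not involve the singularities of $X$, the ramification of the
$p_i$ or the heights of the equations. The proof uses the classification of
finite simple groups, through (\ref{groups.say}.4).

\begin{defn}[Obstructions]\label{obs.defn}
For $x\in X(\Omega)$, let $\dist_x(X)$ be the space of $\Omega$-linear
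functionals on $\o_{X_\Omega,x}$ that vanish on a power of the maximal ideal.
It contains the tangent space at $x$. The direct sum $\dist(X)$ over all
$x\in X(\Omega)$ is covariant in $X$. The {\it boundaries} of a gluing datum
are the elements of
$$
B(Z):=\operatorname{im}\bigl[\,p_{1*}-p_{2*}:\dist(Z)\to\dist(X)\bigr].
$$
A $k$-derivation $\theta$ of $\Omega$ gives a tangent vector $\theta x$ at $x$,
whose value on a local section $f$ of $\o_X$ is $\theta\bigl(f(x)\bigr)$. One
can think of $x$ as a moving point and of $\theta x$ as its velocity.

An {\it obstruction} is a triple $(\Omega,\theta,x)$ such that
$0\neq\theta x\in B(Z)$.
\end{defn}

\begin{thm}\label{crit.thm}
A gluing datum has a geometric quotient iff it is finitary and has no
obstruction.
\end{thm}

\begin{thm}\label{alg.thm}
There is an algorithm that takes a gluing datum $Z\toto X$ over $\bar\q$, with
$X$ a projective scheme, and decides whether it is finitary and whether $X/Z$
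exists. If the quotient exists, the algorithm constructs it.
\end{thm}

The quotient need not be projective here, see \cite[Exmp.14]{kol}. Two further
consequences of (\ref{crit.thm}) hold without any projectivity assumption. The
second says that one can read off the answer in characteristic 0 from the
quotients in characteristic $p$.

\begin{cor}\label{constr.cor}
Let $Z\toto X$ be a finitary datum over a $k$-variety $S$. The set of points
$s\in S$ such that $X_s/Z_s$ exists is constructible.
\end{cor}

\begin{cor}\label{modp.cor}
Let $Z\toto X$ be a finitary datum over a number field. For all but finitely
many primes $\mathfrak p$ the quotient
$q_{\mathfrak p}:X_{\mathfrak p}\to X_{\mathfrak p}/Z_{\mathfrak p}$ of the
reduction exists, and the following are equivalent.
\begin{enumerate}
\item $X/Z$ exists.
\item All residue field extensions of $q_{\mathfrak p}$ are separable.
\end{enumerate}
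\end{cor}

Sufficient conditions for the existence of quotients in characteristic 0, in
terms of seminormal stratifications, are given in \cite[Prop.33]{kol} and
\cite[Chap.9]{kol-book}. For the data that come from semi-log-canonical pairs,
finiteness is proved in \cite[Chap.5]{kol-book}. Witaszek \cite{wit} reduced
the mixed characteristic case to characteristic 0. The proof of
(\ref{crit.thm}) follows the inductive plan of \cite[Sec.4]{kol}, with
(\ref{der.prop}) in place of the Frobenius map.

Finitary correspondences on curves are studied in \cite{kri,bel,buc,pak,p-s}.
In particular, Bella\"iche \cite{bel} showed that infinitely many finite
classes force a correspondence on a curve to be finitary, and
\cite{buc,p-s} give quantitative results of this type. The description of pure
dimensional quotients by a group acting on a cover is in \cite{bb} and
\cite[Lem.21]{kol}. There the degree of the cover depends on the cardinality of
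the classes; the point of (\ref{jordan.thm}.1) is to remove this dependence.

Section \ref{exmp.sec} has examples and Section \ref{basic.sec} collects what
we need from \cite{kol}. We prove (\ref{crit.thm}) and its corollaries in
Section \ref{obs.sec}. The proof of (\ref{jordan.thm}) has a group theoretic
part, Section \ref{group.sec}, and a geometric part, Section \ref{pol.sec}. The
algorithm is in Section \ref{alg.sec}. We do not know how to decide whether a
datum is finitary when $X$ is not projective, or when the $p_i$ are only
generically finite.

\section{Examples}\label{exmp.sec}

\begin{exmp}
In \cite[Exmp.11]{kol}, $X$ consists of two copies of $\mathbb A^3$ and
$Z=\mathbb A^2$ maps to them by $p_1=(u,v^2,v^3)$ and $p_2=(u+v,v^2,v^3)$. Take
$\Omega=\overline{k(t)}$, $\theta=d/dt$ and $z=(t,0)$. At $z$ we have
$p_{1*}\partial_v=0$ and $p_{2*}\partial_v=\theta\bigl(p_2(z)\bigr)$. This is an
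obstruction.

Tangent vectors on $Z$ are not enough in general. For $X=\mathbb A^1$,
$Z=\spec k[x,\epsilon]/(\epsilon^{m+1})$, $p_1=x$ and $p_2=x+\epsilon^m$, one
needs a functional of order $m$.
\end{exmp}

\begin{exmp}
Let $\zeta\in k$ be a primitive $m$th root of unity, $m\geq 2$, and let
$Z\subset\p^1\times\p^1$ be the curve $y_2^2+1=\zeta(y_1^2+1)$. It is polarized
by $\o(2)$, and the quotient map is $y\mapsto (y^2+1)^m$. Thus the degree of
$k$ is needed in (\ref{jordan.thm}.2).

Set $x=y^2+1$. The Galois closure of the quotient map is obtained by adjoining
all the $\sqrt{\zeta^ix-1}$, so it has degree $2^{m-1}$ over $X$. Thus we cannot
take $X_1=X$ in (\ref{jordan.thm}.1). The $x$-line is a suitable $X_1$.
\end{exmp}

\begin{exmp}
Let $X$ be an abelian variety with a very ample line bundle $L_0$, and $Z$ the
graph of the translation by a point of order $m$. Then $L_0^m$ is a
polarization. A bound in (\ref{jordan.thm}.2) that used $(L_0^n)$ instead of
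$(L^n)$ would give the conjectured uniform bound for torsion points on
polarized abelian varieties. This is why we ask for $p_1^*L\cong p_2^*L$ and
not just for numerical equivalence.
\end{exmp}

\begin{exmp}
Let $p_i:Z\to Y_i$ be finite surjections of normal projective varieties over
$\bar\q$, viewed as a datum on $Y_1\amalg Y_2$. By (\ref{known.say}.2), it is
finitary iff $\bar\q(Y_1)\cap\bar\q(Y_2)$ has finite index in $\bar\q(Z)$. So
this property is decidable.
\end{exmp}

\section{Basic results}\label{basic.sec}

\begin{say}[Known existence results]\label{known.say}
We use the following three constructions.

(\ref{known.say}.1) \cite[Lem.17]{kol} If there is a finite morphism
$g:X\to S$ with $gp_1=gp_2$, then $X/Z$ exists and
$$
X/Z=\spec_S\ker\bigl[\,p_1^*-p_2^*:g_*\o_X\to (gp_1)_*\o_Z\bigr].
$$
This is stated there for equivalence relations, but it holds for any pair of
finite maps, in any characteristic. Indeed, the kernel commutes with flat base
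change, so we may take $S$ strictly henselian. Then the idempotents of the
kernel correspond to the unions of classes over the closed point. On the
components of $X$ in one class, an invariant morphism lifts to an affine
\'etale chart of its target, and this gives the universal property.

(\ref{known.say}.2) \cite[Lems.21, 22, 28]{kol} Let $X$ be normal and $Z$
reduced, both of pure dimension $n$. The $p_i$ are universally open, so the
iterated fiber products over $X$ of $Z$ and its transpose have pure dimension
$n$. Thus the datum is finitary iff the classes of the generic points are
finite. In this case $X/Z$ exists and is normal. If $X$ is projective then so
is $X/Z$, since the norm of an ample line bundle is ample.

(\ref{known.say}.3) \cite[Thm.38]{kol} Let $T\subset X$ be a closed subspace
and $T\to T'$ a finite morphism such that $\o_{T'}\to\o_T$ is injective. Then
the push-out $Y$ exists, $X\to Y$ is finite and
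$\o_Y=\o_X\times_{\o_T}\o_{T'}$. In particular, if the $p_i$ factor through
$T$ and $T/Z$ exists, then $X/Z$ exists by (\ref{known.say}.1).
\end{say}

\begin{say}\label{vel.say}
For any morphism $g$ we have $g_*(\theta x)=\theta\bigl(g(x)\bigr)$. The vector
$\theta x$ is zero iff $\theta$ vanishes on the residue field of $x$. In
characteristic 0, a derivation that vanishes on a subfield also vanishes on its
algebraic closure. Thus, if $g$ is finite, $\theta x=0$ iff $g_*(\theta x)=0$.
\end{say}

\begin{lem}\label{inherit.lem}
Assume that $Z\toto X$ has no obstruction. Then $Z'\toto X'$ has no obstruction
if one of the following holds:
\begin{enumerate}
\item there is a finite $g:X'\to X$ such that $g_*B(Z')\subset B(Z)$, or
\item $q:X\to X'$ is the geometric quotient of a datum $Z_0\toto X$ such that
$B(Z_0)\subset B(Z)$, and $B(Z')\subset q_*B(Z)$.
\end{enumerate}
\end{lem}

Proof. The first case follows from (\ref{vel.say}). In the second case,
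$0\to\o_{X'}\to\o_X\to\o_{Z_0}$ is an exact sequence of coherent sheaves on
$X'$. By Matlis duality,
$$
\dist(Z_0)\to\dist(X)\stackrel{q_*}{\to}\dist(X')\to 0
$$
is exact. Assume that $\theta x'=q_*\beta$ for some $\beta\in B(Z)$ and choose
$x$ with $q(x)=x'$. Then $\theta x-\beta\in\ker q_*=B(Z_0)\subset B(Z)$. So
$\theta x$ is a boundary, hence $\theta x=0$ and $\theta x'=0$.\qed

\section{Obstructions}\label{obs.sec}

A $k$-derivation $\delta:\o_X\to M$ to a coherent sheaf defines a gluing datum
$\spec(\o_X\oplus M)\toto X$, where $M^2=0$, $p_1^*f=f+\delta f$ and
$p_2^*f=f$. Its classes are single points. Its boundaries $B(\delta)$ are
spanned by the $\phi\circ\delta$, where $\phi$ is a functional on a stalk of
$M_\Omega$ that factors through a quotient of finite length. By the Artin--Rees
lemma, such functionals extend from a subsheaf to $M$. If the quotient
$X/\delta$ exists, then $X\to X/\delta$ is a finite, universal homeomorphism
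and $\o_{X/\delta}=\ker\delta$.

\begin{prop}\label{der.prop}
If $\delta$ has no obstruction then $X/\delta$ exists.
\end{prop}

Proof. Let $m$ be the dimension of the support of $M$ and $\lambda$ the sum of
the lengths of $M$ at the generic points of its $m$-dimensional components. We
use induction on $(m,\lambda)$, the case $M=0$ being trivial.

We start with a reduction step. Let $M_1\subset M$ be a subsheaf and
$\bar\delta:\o_X\to M/M_1$ the induced derivation. It has no obstruction since
$B(\bar\delta)\subset B(\delta)$. Suppose that $q:X\to X_1:=X/\bar\delta$
exists. Then $\delta$ restricts to $\delta_1:\o_{X_1}\to q_*M_1$ and
$B(\delta_1)=q_*B(\delta)$. Thus $\delta_1$ has no obstruction by
(\ref{inherit.lem}.2). If $X_1/\delta_1$ exists then so does $X/\delta$, by
(\ref{known.say}.1). Since $q$ does not change residue fields, $q_*M_1$ and
$M_1$ have the same invariants $(m,\lambda)$.

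Choose $M_1$ such that $M/M_1$ is torsion free of rank 1 on an integral, closed
subspace $V$ of dimension $m$. The invariants of $M_1$ are smaller than those
of $M$. So it is enough to treat the case when $M$ itself is torsion free of
rank 1 on $V$. Let $I$ be the ideal sheaf of $V$. Since $IM=0$, the restriction
of $\delta$ to $I$ is $\o_X$-linear.

Assume first that $\delta(I)=0$. Identify the generic stalk of $M$ with $k(V)$.
Then $\delta$ gives a derivation of $k(V)$, which extends to a derivation
$\theta$ of $\Omega:=\overline{k(V)}$. If $x\in X(\Omega)$ is the generic point
of $V$, then $\theta x\in B(\delta)$. Hence $\theta x=0$ and so $\delta=0$.

Otherwise $M/\delta(I)$ has smaller dimensional support. We apply the reduction
step with $M_1=\delta(I)$. Here $X_1$ exists by induction and $I$ is an ideal
of $\o_{X_1}$. After replacing $X$ by $X_1$, we thus have an ideal $I$ such
that $IM=0$ and $\delta(I)=M$. Then $J:=I\cap\ker\delta$ is an ideal containing
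$I^2$ and
$$
\o_X/J=(\ker\delta)/J\ \oplus\ I/J.
$$
The subring $(\ker\delta)/J\cong\o_X/I$ defines a finite retraction
$V(J)\to V(I)$. The push-out (\ref{known.say}.3) of $X$ along it has structure
sheaf $\ker\delta$, so it is $X/\delta$.\qed

\begin{cor}\label{nilp.cor}
If $Z\toto X$ has no obstruction and $X/\red Z$ exists, then $X/Z$ exists.
\end{cor}

Proof. Let $N\subset\o_Z$ be the nilradical and $Z_j:=V(N^j)$. Assume that
$q_j:X\to X_j:=X/Z_j$ exists for some $j\geq 1$. The two maps $Z_{j+1}\to X_j$
agree on $Z_j$, so they differ by a derivation $\delta$ from $\o_{X_j}$ to the
push forward of $N^j/N^{j+1}$. We have $B(\delta)=q_{j*}B(Z_{j+1})$, hence
$\delta$ has no obstruction by (\ref{inherit.lem}.2). Thus $X_j/\delta$ exists,
and so does $X/Z_{j+1}$.\qed

\begin{say}[Passing to the normalization]\label{norm.say}
Let $X,Z$ be reduced and $n=\dim X$. Let $\bar X\to X$ be the normalization,
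and $C\subset X$, $\bar C\subset\bar X$ the subspaces defined by the conductor.
They have dimension $<n$. Set $X':=\bar X\amalg C$. Since
$\o_X=\o_{\bar X}\times_{\o_{\bar C}}\o_C$, the natural map $g:X'\to X$ is the
geometric quotient of $\bar C\toto X'$.

Let $Z_0$ be the disjoint union of the $n$-dimensional irreducible components
of $\red(\bar X\times_XZ\times_X\bar X)$. Let $Z_1$ be the disjoint union of
the other components and of $\bar C$. The classes of $Z_0\amalg Z_1\toto X'$
are the preimages of the classes of $Z\toto X$, and
$g_*B(Z_0\amalg Z_1)\subset B(Z)$.

The datum $Z_0$ involves only the $n$-dimensional components of $\bar X$. If it
is finitary, then $X'':=X'/Z_0$ exists by (\ref{known.say}.2). The two maps
$Z_1\toto X''$ factor through a closed subspace $T\subset X''$ of dimension
$<n$, and $Z\toto X$ is finitary iff $Z_1\toto T$ is.
\end{say}

\begin{say}[Proof of (\ref{crit.thm})]
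If $q:X\to X/Z$ exists, then the datum is finitary and $q_*B(Z)=0$. By
(\ref{vel.say}) there is no obstruction.

For the converse we use induction on $\dim X$. By (\ref{nilp.cor}) we may
assume that $Z$ is reduced. Then the $p_i$ factor through $\red X$. By
(\ref{inherit.lem}.1) and (\ref{known.say}.3) we may assume that $X$ is reduced
too.

Now use the notation of (\ref{norm.say}). Applying (\ref{inherit.lem}) to
$X'\to X$, $X'\to X''$ and $T\to X''$ in turn, we see that $Z_1\toto T$ has no
obstruction. Thus $T/Z_1$ exists by induction and $Y:=X''/Z_1$ exists by
(\ref{known.say}.3). The finite morphism $X'\to Y$ equalizes
$\bar C\toto X'$, so it descends to $X\to Y$, which is again finite. The two
composites $Z\to Y$ agree on geometric points and $Z$ is reduced, hence they
are equal. We conclude by (\ref{known.say}.1).\qed
\end{say}

\begin{rem}\label{cert.rem}
An obstruction can be given by a finite amount of data. Write
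$\theta x=(p_{1*}-p_{2*})D$ and choose a finitely generated extension
$k\subset K\subset\Omega$ over which $x$, the vector $\theta x$, the points in
the support of $D$ and $D$ itself are defined. Composing $\theta|_K$ with a
$K$-linear projection $\Omega\to K$ gives a derivation of $K$ and does not
change $\theta x$. So we may assume that $\theta(K)\subset K$.
\end{rem}

\begin{say}[Proof of (\ref{constr.cor}) and (\ref{modp.cor})]
For (\ref{constr.cor}), by Noetherian induction it is enough to show that, if
$S$ is integral, the answer is constant on a dense open set. If the quotient of
the generic fiber exists, it extends to a finite invariant morphism over a
dense open set, and (\ref{known.say}.1) applies to the fibers.

Otherwise the generic fiber has an obstruction, defined over a field
$K\supset k(S)$ as in (\ref{cert.rem}). After shrinking $S$, we can write $K$
as the fraction field of a smooth, faithfully flat $\o_S$-algebra $R$ such that
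$\theta(R)\subset R$, $x$ and $D$ are defined over $R$, and $\theta x$ is
nowhere zero. At a generic point of a fiber of $\spec R\to S$ we get an
obstruction for $Z_s\toto X_s$.

In (\ref{modp.cor}), almost all reductions are finitary. By \cite[Thm.6]{kol}
and (\ref{known.say}.3), there is a finite morphism from $X_{\mathfrak p}$ that
equalizes the $p_i$ on $\red Z_{\mathfrak p}$. After composing with a power of
the Frobenius, it equalizes them on $Z_{\mathfrak p}$. So $q_{\mathfrak p}$
exists by (\ref{known.say}.1).

If $q:X\to Y:=X/Z$ exists, stratify $X$ such that $q$ is unramified on each
stratum. This persists modulo almost all $\mathfrak p$, so
$X_{\mathfrak p}\to Y_{\mathfrak p}$ has separable residue field extensions. It
factors through $q_{\mathfrak p}$, which then has the same property.

If $X/Z$ does not exist, spread out an obstruction as above. For almost all
$\mathfrak p$ we get a point $x$ of $X_{\mathfrak p}$ and a derivation that
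vanishes on the residue field of $q_{\mathfrak p}(x)$ but not on that of $x$.
This extension is therefore inseparable.\qed
\end{say}

\section{Vertex stabilizers}\label{group.sec}

From now on, {\it bounded} means bounded above by a computable function of the
parameters in the statement at hand. All groups are finite, $\ell$ is a prime
and ${}^gH:=gHg^{-1}$.

\begin{defn}\label{pair.defn}
A {\it pair of valency $\leq d$} consists of groups $H\subset G$ and a
connected, undirected, $G$-invariant graph on $G/H$ in which every vertex has
at most $d$ neighbors. Let $o$ be the vertex $H$ and fix a list $S$ of at most
$d$ elements of $G$ such that the $so$ are the neighbors of $o$. Then
$\langle S\rangle$ is transitive on the vertices, so a subgroup normalized by
$H$ and $S$ is normal. Moreover $[H:H\cap{}^sH]\leq d$ for $s\in S$.

The pair is {\it faithful} if the core $\bigcap_g{}^gH$ is trivial. Let
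$H_\rho$ be the pointwise stabilizer of the ball of radius $\rho$ around $o$.
Note that $H_{\rho+1}\subset{}^sH_\rho$ for $s\in S$, and that
$H_\rho/H_{\rho+1}$ embeds into a power of the symmetric group $S_d$. Thus, for
a faithful pair, $H$ is {\it $d$-smooth}: all prime divisors of its order are
$\leq d$.

If $N\subset G$ is normal, the image of the graph makes $HN\subset G$ a pair of
valency $\leq d$, with the same $S$. With $V:=H\cap N$ we have
$$
[H:H\cap{}^sH]\geq[HN:HN\cap{}^sHN]\cdot[V:V\cap{}^sV].
$$
Set $\mu(H):=\sum_{s\in S}[H:H\cap{}^sH]\leq d^2$. For a faithful pair, we
conclude that
$$
\mu(HN)\leq\mu(H),\quad\mbox{with strict inequality if $H\cap N\neq 1$.}
\eqno{(\ref{pair.defn}.1)}
$$
\end{defn}

\begin{say}[Results on finite groups]\label{groups.say}
The {\it rank} of a group is the least $r$ such that every subgroup of prime
power order is generated by $r$ elements. It does not increase when passing to
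subquotients, and it is subadditive in extensions.

(\ref{groups.say}.1) If all elementary abelian subgroups of an $\ell$-group $P$
have order $\leq\ell^r$, then the ranks of $P$ and of $\aut P$ are bounded in
terms of $r$. The order of any group is bounded in terms of its rank and
exponent.

These follow from Hall's lemma \cite[Lem.5]{ros} that an $\ell$-group of
automorphisms of an abelian $\ell$-group of rank $r$ has rank
$\leq r(5r-1)/2$; see also \cite{b-h}. Indeed, given an $\ell$-group
$Q\subset\aut P$, let $B\subset P$ be maximal among the $Q$-invariant, abelian,
normal subgroups. Then $P/B$ embeds into $\aut B$ and the kernel of
$Q\to\aut B$ embeds into the group of cocycles $Z^1(P/B,B)$. The other Sylow
subgroups of $\aut P$ act faithfully on the Frattini quotient of $P$.

(\ref{groups.say}.2) Every $\ell$-group $P$ has a characteristic subgroup $C$
such that $C/Z(C)$ is elementary abelian and $C_P(C)=Z(C)$. This is Thompson's
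critical subgroup \cite[5.3.11]{gor}.

(\ref{groups.say}.3) The generalized Fitting subgroup $F^*(G)$ is the central
product of the maximal normal $\ell$-subgroups $O_\ell(G)$ and of the
components (the quasisimple subnormal subgroups) of $G$. Its centralizer in $G$
is its center \cite[Sec.31]{asch}.

(\ref{groups.say}.4) Let $T$ be a nonabelian simple group. The classification
implies the following, see \cite[Chap.5]{k-l}. The rank of $\out T$ is bounded
by an absolute constant. If the alternating group $A_m$ is not a subquotient of
$T$, then $T$ embeds into $\GL_r$ over some field, with $r$ bounded in terms of
$m$. If $T$ is $d$-smooth then, by Zsigmondy's theorem, $|T|$ is bounded in
terms of $d$.
\end{say}

Bounding vertex stabilizers by passing to normal quotients is a standard
method, see \cite{psv}. Composition factors of bounded rank are treated in
\cite{ppss} using the product theorem. The next lemma replaces it by a
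maximality argument in the style of \cite{b-l}.

\begin{lem}\label{linear.lem}
Let $H\subset G$ be a faithful pair of valency $\leq d$ and $N$ a nonabelian,
minimal normal subgroup of $G$ that embeds into $\GL_r$ over some field. Then
$V:=H\cap N$ has bounded order.
\end{lem}

Proof. Let $P$ be the Fitting subgroup of $V$ and $g\in H\cup S$. The core
$V_1$ of $V\cap{}^gV$ in ${}^gV$ has index $\leq d!$ in ${}^gV$, hence also in
$V$. The group $P\cap V_1$ is nilpotent and normal in $V_1$, so it lies in the
Fitting subgroup ${}^gP$ of ${}^gV$. Thus $[P:P\cap{}^gP]\leq d!$. It follows
that, if $P_0\subset P$ has index $a$, then $P_0\cap{}^gP_0$ has index
$\leq a^2d!$ in $P$.

Start with $P_0=P$. If the centralizer $C_N(P_0)$ is not normalized by some
$g\in H\cup S$, replace $P_0$ by $P_0\cap{}^gP_0$. This strictly increases the
centralizer. Centralizers in $N$ are cut out by linear subspaces of matrices,
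so the process stops after at most $r^2$ steps. At the end $P_0$ has bounded
index in $P$ and $C_N(P_0)$ is normal in $G$. If $P_0\neq1$ then $C_N(P_0)$
contains $Z(P_0)\neq1$, hence it equals $N$. This is impossible since $Z(N)=1$.
So $P_0=1$ and $|P|$ is bounded.

The components of $V$ are $d$-smooth, hence of bounded order. There are at most
$r^2$ of them, since their partial products have strictly decreasing
centralizers. Thus $F^*(V)$ has bounded order, and so does $V$ by
(\ref{groups.say}.3).\qed

\begin{lem}\label{exp.lem}
Let $H\subset G$ be a faithful pair of valency $\leq d$. Assume that every
nonabelian chief factor of $G$ embeds into $\GL_r$ over some field. Then $H$
has bounded exponent.
\end{lem}

Proof. We use induction on $\mu(H)$. Let $N_0$ be maximal among the normal
subgroups with $\mu(HN_0)=\mu(H)$. Then $H\cap N_0=1$ by (\ref{pair.defn}.1),
and $N_0$ is the core of $HN_0$. Replacing $G$ by $G/N_0$, we may assume that
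$\mu(HN)<\mu(H)$ for every normal subgroup $N\neq1$. We may also assume that
$G\neq 1$.

Let $N$ be a minimal normal subgroup and $K$ the core of $HN$. Set
$U:=H\cap K$ and $V:=H\cap N$. Then $K=UN$, and $H/U$ has bounded exponent by
induction. It remains to bound the exponent of $U$. Set $e:=d!$.
\medskip

{\it Claim.} There is a bounded $c\geq 1$ such that the exponent of $V$ divides
$c$ and $u^c$ centralizes $V$ for every $u\in U$.
\medskip

If $V=1$ or $N$ is nonabelian, take $c=|V|!$ and use (\ref{linear.lem}).
Otherwise $N$ is an elementary abelian $\ell$-group and $V\neq{}^sV$ for some
$s\in S$. Both $V$ and ${}^sV$ are normalized by $K$, so
$Q:=V/(V\cap{}^sV)$ is a nonzero $K$-module with at most $d$ elements. Hence
$\ell\leq d$, and the subgroup $K'$ generated by the $e$th powers in $K$ acts
trivially on $Q$. By Clifford's theorem $N$ is a semisimple $K$-module, so
$C_N(K')\neq1$. This subgroup is normal in $G$, hence it equals $N$. Thus $c=e$
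works, proving the Claim.

For $u\in U$ and $x\in V$ we have $(ux)^c=u^cx'$ with $x'\in V$. By the Claim,
$$
(ux)^{c^2}=u^{c^2}.
$$
Given $u\in U$ and $s\in S$, use $K=({}^sU)N$ to find $w\in{}^sU$ with
$wN=uN$. Since $[{}^sU:{}^sU\cap U]\leq d$, we have $w^e\in U$, hence
$w^e\in u^eV$. Therefore $u^{ec^2}=w^{ec^2}$. So the set of $ec^2$th powers of
elements of $U$ is invariant under conjugation by $S$, and clearly also by $H$.
It generates a normal subgroup of $G$ contained in $H$, which must be trivial.
\qed

\begin{defn}\label{M.defn}
Fix $d$. For $\ell\leq d$ choose a critical subgroup $C\subset O_\ell(G)$.
Commutators in $C$ are central and killed by $\ell$, so $x\mapsto x^{\ell^2}$
is an endomorphism of $C$. Let $D_\ell$ be its kernel. Let $M(G)$ be the
product of the $D_\ell$ and of the $d$-smooth components of $G$.

By (\ref{groups.say}.2) and (\ref{groups.say}.4), $M(G)$ has a filtration by
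characteristic subgroups of $G$ whose quotients are powers $T^t$ of simple
groups, possibly of prime order. The length of the filtration and the orders
$|T|$ are bounded in terms of $d$. The exponents $t$ need not be bounded.
\end{defn}

\begin{prop}\label{stab.prop}
Let $H\subset G$ be a faithful pair of valency $\leq d$. Assume that
\begin{enumerate}
\item for $\ell>d$, every elementary abelian $\ell$-subgroup of $G$ has order
$\leq\ell^r$, and
\item $|M(G)|\leq r$ and $M(G)\cap H=1$.
\end{enumerate}
Then $H_\rho=1$ for a bounded $\rho$. In particular, $|H|$ is bounded.
\end{prop}

Proof. Let $N_j$ run through the groups $O_\ell(G)$ and the products of the
conjugacy classes of components. Set $C_j:=C_G(N_j)$. Then $\bigcap C_j$ is the
center of $F^*(G)$. Its elements of prime order $\ell\leq d$ lie in $D_\ell$ by
(\ref{groups.say}.2). Since $H$ is $d$-smooth, we get that
$$
H\cap\textstyle\bigcap_j C_j=1.\eqno{(\ref{stab.prop}.3)}
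$$

{\it Step 1: the groups $G/C_j$.} For $\ell>d$, the Sylow $\ell$-subgroups of
$G$ have bounded rank by (1) and (\ref{groups.say}.1). For $\ell\leq d$, all
elementary abelian subgroups of the critical subgroup $C$ lie in $D_\ell$. So
$C$ and $\aut C$ have bounded rank, and so does $O_\ell(G)$. Thus $G/C_j$ has
bounded rank whenever $N_j=O_\ell(G)$.

Next let $N_j$ be a product of $t$ components with simple quotient $T$. If $T$
is $d$-smooth, then $t$ is bounded by (2). Otherwise $(\z/\ell)^t$ is a
subquotient of $G$ for some $\ell>d$, and $t$ is again bounded. The unique
minimal normal subgroup of $G/C_j$ is $T^t$. The quotient by it embeds into
$\out(T)\wr S_t$, so it has bounded rank.
\medskip

{\it Step 2: the images of $H$.} Since $\bigcap C_j$ is abelian, every
nonabelian chief factor $T^t$ of $G$ occurs in some $G/C_j$. So $t$ is bounded
by Step 1. Looking at the least prime $\ell>d$, we see that the alternating
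subquotients of $G$ have bounded degree. Thus $T^t$ embeds into a general
linear group of bounded dimension by (\ref{groups.say}.4), and $H$ has bounded
exponent by (\ref{exp.lem}).

It follows that $|HC_j/C_j|\leq c$ for a bounded $c$. For $N_j=O_\ell(G)$ this
is (\ref{groups.say}.1). If $N_j$ is a product of $d$-smooth components, then
$G/C_j$ itself has bounded order. In the remaining case, $HC_j/C_j$ does not
contain $T^t$, so its core is trivial. Its intersection with $T^t$ is bounded
by (\ref{linear.lem}), and the quotient by this intersection has bounded rank
and exponent.
\medskip

{\it Step 3: putting the factors together.} The number of the $C_j$ need not be
bounded, so one more argument is needed. For each $j$ there is a $\rho\leq c$
such that $K_j:=H_\rho C_j=H_{\rho+1}C_j$. Then $K_j\subset{}^sK_j$ for
$s\in S$, so $K_j$ is normal in $G$. It contains $H_c$, and $|K_j/C_j|\leq c$.

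Set $\Lambda:=\langle S\rangle$ and let $\Lambda_0$ be the intersection of the
kernels of all homomorphisms from $\Lambda$ to the symmetric group $S_c$. Its
index $a$ is bounded since $|S|\leq d$, and it acts trivially on every
$K_j/C_j$. Every coset of $\Lambda_0$ contains a word of length $\leq a$ in $S$
and its inverses, and $\Lambda_0$ is generated by words of length $\leq2a$.

Let $\lambda$ be such a generator and $u\in H_{c+2a}$. Since $\lambda$ moves
$o$ by at most $2a$, the commutator $[\lambda,u]$ lies in $H$. It also lies in
every $C_j$, so it is trivial by (\ref{stab.prop}.3). Thus $u$ commutes with
$\Lambda_0$. It fixes the ball of radius $a$, whose $\Lambda_0$-translates
cover the graph. Hence $u=1$.\qed

\section{Polarized data}\label{pol.sec}

We check the assumptions of (\ref{stab.prop}) using the fact that the degree of
a finite map divides the self-intersection of any line bundle that descends.
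For group actions, divisibility arguments of this kind are used in
\cite{hau,xu,k-z}. Here we have no control over the variety on which the group
acts, and the small primes need the separate argument (\ref{step.lem}).

\begin{say}[The graph of a datum]\label{graph.say}
Until (\ref{jordan.pf}) assume that $k=\bar k$. Let $Z\toto X$ be a finitary
datum satisfying (\ref{pol.defn}.1), $Y:=X/Z$ and $d:=\deg p_1+\deg p_2$. Let
$\pi:W\to X$ be the Galois closure of $X\to Y$, and write $Y=W/G$, $X=W/H$. We
identify $G/H$ with the set of $Y$-morphisms $\alpha:W\to X$. Join $\alpha$ and
$\beta$ if $(\alpha,\beta)$ or $(\beta,\alpha)$ maps $W$ into the image of $Z$
in $X\times X$. Evaluation at a geometric generic point of $W$ identifies $G/H$
with a class. So the graph is connected, and $H\subset G$ is a faithful pair of
valency $\leq d$.

Assume now that $L$ is a polarization. Each component of $Z$ has degree
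$\leq d$ over the normalization $\Gamma$ of its image in $X\times X$. Taking
norms, the two pull backs of $L^{d!}$ to $\Gamma$ are isomorphic. We replace
$L$ by $L^{d!}$. Then $\alpha^*L\cong\beta^*L$ for adjacent $\alpha,\beta$,
hence for all $\alpha,\beta$. That is, $\cL:=\pi^*L$ satisfies
$$
g^*\cL\cong\cL\quad\mbox{for every $g\in G$.}
$$
For a subgroup $G'\subset G$, the obstruction to linearizing $\cL$ lies in
$H^2(G',k^*)$. A linearized line bundle descends to $W/G'$ iff the stabilizer
of every point acts trivially on the fiber \cite[Thm.2.3]{d-n}.
\end{say}

\begin{lem}\label{large.lem}
If $\ell>d$, every elementary abelian $\ell$-subgroup $E\subset G$ has order
$\leq\ell^{2n}(L^n)$.
\end{lem}

Proof. Since $\ell$ kills $H^2(E,k^*)$, we can linearize $\cL^\ell$. Then
$\cL^{\ell^2}$ descends to $W/E$. Thus $|E|$ divides
$\ell^{2n}(\cL^n)=\ell^{2n}|H|(L^n)$, and $|H|$ is prime to $\ell$.\qed

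\begin{lem}\label{step.lem}
Let $M\cong T^t$ be a normal subgroup of $G$, where $T$ is simple of order $b$,
possibly abelian. Let $h:X\to X':=W/MH$ be the natural map and $D$ its degree.
Then there is an $a\geq 1$ such that $L^a$ is the pull back of a line bundle on
$X'$. Both $a$ and $D$ are bounded in terms of $b$ and of the size of the datum.
\end{lem}

Proof. The group $H^2(M,k^*)$ is killed by $b$, and so is every character of a
subgroup of $M$. Thus $\cL^b$ has an $M$-linearization, and the induced
linearization of $\cL^{b^2}$ does not depend on its choice. The latter is
therefore preserved by the natural action of $H$ on $\cL^{b^2}$, and the two
actions agree on $M\cap H$. Together they give an $MH$-linearization.

Let $c$ be the exponent of the permutation group induced by $MH$ on $MH/H$. If
$g\in MH$ fixes a point of $W$, then $g^c$ lies in $H$, so it acts trivially on
the fiber over that point. Thus, for $a:=b^2c$, the bundle $\cL^a$ descends to
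$X'$. Since the linearization extends the natural one of $H$, the descended
bundle pulls back to $L^a$. In particular,
$$
D\quad\mbox{divides}\quad (b^2c)^n(L^n).\eqno{(\ref{step.lem}.1)}
$$
Since $c\leq D!$, it remains to bound $D$. The point is that $D$ grows
exponentially with the number of relevant factors of $M$, but the prime powers
in $c$ that matter grow only linearly.

If $T=\z/\ell$, then $D=\ell^m$ and $MH$ acts on $MH/H\cong\f_\ell^m$ by affine
maps. An $\ell$-element of $\GL_{m+1}(\f_\ell)$ has order $<\ell(m+1)$. So
(\ref{step.lem}.1) gives
$$
\ell^m\leq\bigl(\ell^3(m+1)\bigr)^n(L^n),
$$
which bounds $m$.

If $T$ is nonabelian, let $M_1=T^m$ be the product of those simple factors of
$M$ that are not contained in $H$. We may assume that $m\geq1$. The group $M_1$
is normal in $MH$ and transitive on $MH/H$. An element of $H$ that centralizes
$M_1$ acts trivially on $MH/H$. Since $\aut M_1=\aut(T)\wr S_m$, it follows
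that $c$ divides $b\cdot b!\cdot\operatorname{lcm}(1,\dots,m)$. Every prime
divisor of $D$ divides $b$, so (\ref{step.lem}.1) gives
$$
D\leq\bigl(b^3\,b!\,m\bigr)^{nb}(L^n).
$$
It is thus enough to show that $D\geq2^{m/2}$.

Set $V:=M_1\cap H$, so $D=[M_1:V]$. Let $J$ be a minimal set of factors such
that $VT^J=M_1$, and $J'$ its complement. Multiplying $V$ by the factors in $J$
one at a time gives a strictly increasing chain of subgroups, so
$D\geq2^{|J|}$. Since $V$ projects onto $T^{J'}$, the group $V\cap T^{J'}$ is
normal in $T^{J'}$. It contains no simple factor, hence it is trivial. So $V$
embeds into $T^J$, which shows that $|J'|\leq|J|$. Therefore $|J|\geq m/2$.\qed

\begin{say}[Iterating (\ref{step.lem})]\label{iter.say}
Let $L'$ be the norm of $L^a$ under $h$. It is ample and globally generated,
and $h^*L'\cong L^{aD}$. Thus $Z\toto X'$, polarized by $L'$, is a finitary
datum of bounded size with the same quotient $Y$. Its pair is
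$MH/K\subset G/K$, where $K$ is the core of $MH$, and its graph is the image of
the graph of $Z\toto X$.

We can therefore apply (\ref{step.lem}) successively to the images of the terms
of the filtration in (\ref{M.defn}). We conclude that $X\to W/M(G)H$ has
bounded degree and that $Z\toto W/M(G)H$ is again a polarized datum of bounded
size.
\end{say}

\begin{say}[Proof of (\ref{jordan.thm})]\label{jordan.pf}
First we work over $\bar k$. Fix $d$ to be $\deg p_1+\deg p_2$ for the original
datum. It bounds the valency of all graphs below, and we use it in
(\ref{M.defn}).

If $M(G)\cap H\neq1$, replace $X$ by $W/M(G)H$ as in (\ref{iter.say}). By
(\ref{pair.defn}.1) this lowers $\mu$, so it can happen at most $d^2$ times. We
arrive at a map $X\to X_1$ of bounded degree and a polarized datum $Z\toto X_1$
of bounded size. From now on $W,G,H,L,\cL$ refer to this datum.

Now $M(G)\cap H=1$, so $|M(G)|$ is the degree of $X_1\to W/M(G)H$. It is
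bounded by (\ref{iter.say}). Since $H$ is $d$-smooth, the proof of
(\ref{large.lem}) applies to every $\ell>d$. Thus (\ref{stab.prop}) shows that
$H_\rho=1$ for a bounded $\rho$, and that $|H|$ is bounded.

Consequently $(\cL^n)=|H|(L^n)$ is bounded. The complete linear system of $\cL$
gives a finite, $G$-equivariant morphism $\phi:W\to\p^m$. Its image is
nondegenerate of degree $\leq(\cL^n)$, so $m<(\cL^n)+n$. The kernel $G_0$ of
$$
G\to\operatorname{PGL}_{m+1}\subset\GL_{(m+1)^2}\eqno{(\ref{jordan.pf}.1)}
$$
has order $\leq\deg\phi\leq(\cL^n)$. By Jordan's theorem there is a subgroup
$G_1\supset G_0$ of bounded index such that $G_1/G_0$ is abelian, hence
diagonalizable. So $G_1$ has a bounded number of generators, each with at most
$|G_0|$ conjugates. The center of $G_1$ thus has bounded index, proving (1).

Next let $k$ be a number field. At each stage, let $A$ be the Galois group of
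the Galois closure of $k(X)/k(Y)$. It acts faithfully on the graph and contains
$G$ as a normal subgroup. The subgroups in (\ref{M.defn}) are characteristic in
$G$, hence normal in $A$. So all the intermediate varieties above are defined
over $k$, and so are their polarizations, being powers of norms.

Consider $A$ for the final datum $Z\toto X_1$. Let $\sigma\in A$ fix the ball
of radius $\rho+1$ pointwise. For $s\in S$, the element
$\sigma^{-1}s^{-1}\sigma s\in G$ fixes the ball of radius $\rho$, so it is
trivial. Thus $\sigma$ fixes a vertex and commutes with a transitive group,
hence $\sigma=1$. So the stabilizer of $o$ in $A$ has bounded order, and
$[A:G]$ is bounded.

It follows that $W$, $\cL$ and the elements of $G$ are defined over an
extension $k'/k$ of bounded degree. The isomorphisms $g^*\cL\cong\cL$ exist
over $k'$ since $W$ is projective and geometrically integral. Thus
(\ref{jordan.pf}.1) is defined over $k'$, and $G/G_0$ embeds into $\GL_r(\q)$
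for $r=(m+1)^2[k':\q]$. By Minkowski's theorem (see \cite{serre}), $|G|$ is
bounded. So $X\to Y$ has bounded degree. Since $Y$ is normal, this degree
bounds the cardinality of every fiber, proving (2).\qed
\end{say}

\section{The algorithm}\label{alg.sec}

We work over $\bar\q$. We use that first order statements about $\bar\q$ are
decidable, and that normalizations, resolutions, norms of line bundles,
coherent cohomology and the singular cohomology of the complex points are
computable; cf.\ \cite{ptl}. To apply (\ref{jordan.thm}) we have to find a
polarization, or to rule one out.

\begin{lem}\label{test.lem}
One can decide whether a line bundle on a normal projective variety is ample,
and whether it is torsion.
\end{lem}

Proof. For ampleness, search simultaneously for a very ample power and for a
subvariety that violates the Nakai--Moishezon criterion. Exactly one of the
searches ends.

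For torsion, pull back to a resolution $V$; this is injective on Picard groups.
Choose a number field $k$ over which $V$ and the bundle are defined. The
torsion of the N\'eron--Severi group embeds into $H^2(V(\mathbb C),\z)$. Let
$\f_q$ be the residue field of an odd, unramified prime of good reduction for
$V$. The torsion of $\pic^0_V(k)$ embeds into the $\f_q$-points of an abelian
variety of dimension $b_1(V)/2$, so it has order $\leq(1+\sqrt q)^{b_1(V)}$.
Thus only finitely many powers need to be tested for triviality.\qed

\begin{lem}\label{list.lem}
Given a datum satisfying (\ref{pol.defn}.1), one can compute a finite list of
line bundles on $X$ with the following property. If the datum is finitary, then
some $L$ on the list is ample and $p_1^*L\otimes p_2^*L^{-1}$ is torsion.
\end{lem}

Proof. Replace $Z$ by its disjoint union with its transpose. Then $p_1,p_2$
have the same degree $d$. Let $\tau:\pic(X)\to\pic(X)$ be the pull back by
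$p_2$ followed by the norm under $p_1$. It acts on the abelian variety
$\pic^0(X)$ and on the N\'eron--Severi group. Multiplying the two
characteristic polynomials, we see that $\tau$ has a minimal polynomial $P$ on
$\pic(X)_\q$, which is monic, integral and of degree at most
$2h^1(X,\o_X)+b_2(X)$.

Assume that the datum is finitary and use the notation of (\ref{graph.say}).
Let $\mathbf A$ be the matrix whose $(\alpha,\beta)$-entry is the number of
points of $Z$ over $(\alpha(w),\beta(w))$, for a general $w\in W$. It is the
adjacency matrix of a connected multigraph that is regular of degree $d$. So it
is symmetric, its eigenvalues lie in $[-d,d]$, and the projection to the
eigenspace of $d$ is the averaging map. By the definition of the norm,
$$
\alpha^*(\tau L)=\textstyle\sum_\beta\mathbf A_{\alpha\beta}\,\beta^*L
\quad\mbox{in $\pic(W)_\q$.}
$$
The map $L\mapsto(\alpha^*L)_\alpha$ is injective on $\pic(X)_\q$, so $P$
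divides the minimal polynomial of $\mathbf A$. Hence its roots are simple and
lie in $[-d,d]$. This leaves an explicit, finite list of possibilities for $P$.

Line bundles pulled back from $Y$ show that $d$ is a root. Write $P=(x-d)Q$,
then $Q(d)>0$. If $L_0$ is ample and $L:=Q(\tau)L_0$, then
$$
\alpha^*L=\frac{Q(d)}{[G:H]}\sum_\beta\beta^*L_0
$$
is ample and independent of $\alpha$. So $L$ has the required properties. Our
list consists of the $Q(\tau)L_0$, where $L_0$ is fixed and $(x-d)Q$ runs
through the possible values of $P$.\qed

\begin{say}[Proof of (\ref{alg.thm})]
The first three steps decide whether the datum is finitary.
\medskip

{\it Step 1.} Assume that (\ref{pol.defn}.1) holds. Test the line bundles of
(\ref{list.lem}) using (\ref{test.lem}). If none of them passes, the datum is
not finitary. Otherwise we find a power of one of them that is a polarization.
Choose a number field of definition and compute the number $c$ given by
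(\ref{jordan.thm}.2). The datum is finitary iff every class has at most $c$
elements, and this is a first order statement.
\medskip

{\it Step 2.} Assume that $X$ is normal and $Z$ is reduced, both of pure
dimension $n$. Data of dimension 0 are finitary, so let $n\geq1$. Let
$X_1,\dots,X_m$ be the components of $X$. The chains of at most $2m$ gluings,
in either direction, that start and end in $X_i$ are parametrized by iterated
fiber products. These have pure dimension $n$ by (\ref{known.say}.2). The
disjoint union of their normalizations is a datum $Z_i\toto X_i$ as in Step 1.

Every component of $Z$ maps onto a component of $X$ under each $p_j$. So, if a
class meets $X_i$, all its points are within $m-1$ gluings of $X_i$. Given a
chain of any length with ends in $X_i$, we can replace each of its inner points
by such a nearby point of $X_i$. Consecutive points are then at most $2m-1$
gluings apart. Thus the classes of $Z_i\toto X_i$ are the nonempty
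intersections of the classes of $Z\toto X$ with $X_i$. Hence $Z\toto X$ is
finitary iff every $Z_i\toto X_i$ is.
\medskip

{\it Step 3.} In general we use induction on $\dim X$. The classes depend only
on $\red X$ and $\red Z$, so (\ref{norm.say}) applies. Use Step 2 on $Z_0$. If
it is not finitary, neither is $Z$. Otherwise $X''$ is projective. We find its
$n$-dimensional part by searching for a finite surjection onto a normal
projective scheme whose geometric fibers are the classes of $Z_0$. It remains
to decide whether $Z_1\toto T$ is finitary, and $T$ is a projective scheme of
smaller dimension.
\medskip

{\it Step 4.} Let the datum be finitary. We run two searches simultaneously.

The first looks for a finite morphism $g:X\to Y$ to a space such that
$gp_1=gp_2$. A candidate consists of a closed, \'etale equivalence relation
$R\subset U\times U$ on an affine scheme, an \'etale cover $\tilde X\to X$ and
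a morphism $\tilde X\to U$. We check that $\tilde X\to U$ is quasi finite, and
that the maps from $\tilde X\times_X\tilde X$ and
$\tilde X\times_XZ\times_X\tilde X$ to $U\times U$ factor through $R$. Since
$X$ is proper, the resulting morphism $X\to U/R$ is then finite.

The second looks for an obstruction in the form given by (\ref{cert.rem}).
Checking a candidate is linear algebra over a finitely generated field.

By (\ref{crit.thm}), exactly one of the searches ends. If it is the second,
there is no geometric quotient. If it is the first, the quotient is given by
the formula in (\ref{known.say}.1).\qed
\end{say}

\end{document}
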